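\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dimh}{dim_H}
\DeclareMathOperator{\cdimh}{\mathcal{C}dim_H}
\DeclareMathOperator{\cdimb}{\mathcal{C}\overline{dim}_B}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}

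\begin{document}

\title{The conformal dimension of fractal percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the conformal dimension of fractal percolation almost surely equals the critical exponent of an expected discrete modulus. It is zero below the connectivity threshold and larger than one above it. The relative gap between the Hausdorff and conformal dimensions is comparable to $1-p$, where $p$ is the retention probability, and in the plane we compute its leading term as $p\to1$.
\end{abstract}

\maketitle

\section{Introduction}

Fractal percolation is the simplest random counterpart of a self-similar carpet. Rossi and Suomala \cite{RS} proved that its Hausdorff dimension can almost surely be lowered by a quasisymmetric mapping, and they asked for the value of its conformal dimension. In this paper we identify this value as a critical exponent, for all retention probabilities and in every dimension $d\ge2$. We then use the formula to describe how the conformal dimension depends on the retention probability.

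\subsection{Conformal dimension}
Let $\eta$ be a homeomorphism of $[0,\infty)$. A homeomorphism $f\colon(X,\varrho)\to(Y,\varrho')$ is \emph{$\eta$-quasisymmetric} if
\[
\frac{\varrho'(f(x),f(y))}{\varrho'(f(x),f(z))}\le\eta\left(\frac{\varrho(x,y)}{\varrho(x,z)}\right)\qquad\text{whenever }x\ne z.
\]
The \emph{conformal dimension} $\cdimh X$ is the infimum of $\dimh Y$ over all quasisymmetric images $Y$ of $X$. Using the upper box dimension of $Y$ instead, we get $\cdimb X\ge\cdimh X$. The monograph \cite{MT} is a general reference.

\subsection{Conformal dimension of self-similar and random sets}
For a compact doubling space, the conformal \emph{Assouad} dimension is the critical exponent of a discrete modulus, taken uniformly over all locations and scales. This is due to Carrasco Piaggio \cite{CP}, Keith and Kleiner (unpublished) and Murugan \cite{Mu}, following Keith and Laakso \cite{KL}; see also \cite{BK}. Eriksson-Bique \cite{EB} proved that the same exponent gives $\cdimh X$ when $X$ is quasiself-similar, connected and locally connected. No closed form for the exponent is known even for the Sierpi\'nski carpet, see \cite{Kw}. These theorems do not give the conformal dimension of fractal percolation, which contains arbitrarily deep full grids and has conformal Assouad dimension $d$.

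Among random spaces, the conformal dimension is known for the Brownian graph \cite{BHL}, the Brownian sphere \cite{MiT1} and the Brownian tree \cite{MiT2}. Anttila, Eriksson-Bique and Py\"or\"al\"a \cite{AEP} showed that it equals $d$ for fat fractal percolation, where the retention probabilities tend to one with the level. For the classical set $E\subset[0,1]^d$, with $M$-adic subdivision and retention probability $p$, the best estimate that we know of is still that of \cite{RS}:
\begin{equation}\label{eq:RS}
\cdimh E\le\dimh E+\log_M\left(1-(1-2/M)^d(1-p)^{M^d-(M-2)^d}\right).
\end{equation}
With Kovalev's theorem \cite{Ko}, this gives $\cdimh E=0$ if $\dimh E$ is at most slightly above one. We have not found any lower bound in the literature, apart from the bound $1$ for sets containing a nontrivial continuum. Fraser and Tyson \cite{FT} discuss other conformal dimensions of $E$ and pose questions about them.

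\subsection{Main results}
Fix $d\ge2$, $M\ge3$ and $M^{-d}<p<1$. Almost surely on $E\ne\varnothing$,
\[
\dimh E=s(p):=d+\log_Mp .
\]
Run the process independently in every unit cube of $\R^d$. Let $X_{q,n}$ be the discrete $q$-modulus of the chains of surviving cubes of level $n$ that join $[0,1]^d$ to the boundary of $[-1,2]^d$; the precise definition is \eqref{eq:mod}. Set
\[
q_c(p)=\inf\left\{q>0:\EE X_{q,n}\to0\text{ as }n\to\infty\right\}.
\]

\begin{theorem}\label{thm:main}
Almost surely on $E\neq\varnothing$, we have $\cdimh E=\cdimb E=q_c(p)$.
\end{theorem}

Let $p_c$ be the supremum of those $p$ for which $E$ is almost surely totally disconnected. It is known that $p_c<1$, see \cite{CCD,BC}, and clearly $s(p_c)\ge1$.

\begin{theorem}\label{thm:phase}
If $p<p_c$, then $q_c(p)=0$. On $[p_c,1)$ the function $q_c$ is strictly increasing and right-continuous, and
\[
q_c(p)\ge\frac{s(p)}{s(p_c)}.
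\]
In particular, $q_c(p_c)\ge1$, and $q_c(p)>1$ for all $p>p_c$.
\end{theorem}

For example, if $d=2$ and $M=3$, then $p_c>0.784$ by \cite{Don} and \cite{BC}. Thus $\cdimh E=0$ whenever $s(p)\le1.778$, while \eqref{eq:RS} gives this up to about $1.004$. Our last result replaces the gap in \eqref{eq:RS} by one of the correct order.

\begin{theorem}\label{thm:gap}
There are $c,C>0$, depending only on $M$ and $d$, such that
\[
c(1-p)\le1-\frac{q_c(p)}{s(p)}\le C(1-p)\qquad\text{for all }M^{-d}<p<1.
\]
If $d=2$, then, as $p\to1$,
\[
q_c(p)=2-\frac{\Gamma(1/4)^4}{8\pi^2}\cdot\frac{1-p}{\log M}+o(1-p).
\]
\end{theorem}

The constant is $2.188\ldots$, whereas the corresponding constant for $s(p)$ is $1$. We do not obtain a closed form for $q_c(p)$ when $p\ge p_c$, and we do not decide whether $q_c(p_c)>1$.

Theorems \ref{thm:main} and \ref{thm:phase} are proved in Section \ref{sec:cd}. For the upper bound we turn admissible weights into a metric, as in \cite{CP}; random versions of that construction appear in \cite{MiT1,MiT2}. For the lower bound we use the idea of \cite{EB}: a cover coming from Hausdorff dimension can be iterated if admissibility is tested on disjoint balls. The new difficulty is that this cover depends on the randomness inside its own members, which we overcome by working with high moments. Theorem \ref{thm:gap} is proved in Section \ref{sec:gap} by correcting a potential, or a flow, around each hole in turn.

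\section{Fractal percolation and discrete modulus}\label{sec:mod}

We use the maximum norm on $\R^d$ and write $I=[0,1]^d$. Let $\QQ_n$, $n\ge0$, be the family of closed $M$-adic cubes in $\R^d$ of side $M^{-n}$. We call $|Q|=n$ the \emph{level} of $Q\in\QQ_n$, and $\lambda Q$ denotes the concentric dilate of $Q$. For $Q,Q'\in\QQ_n$, let $\Delta(Q,Q')$ be $M^n$ times the distance between their centres. We write $Q\sim Q'$ if $\Delta(Q,Q')\le1$, that is, if the cubes intersect.

Each cube of positive level is \emph{retained} with probability $p$, independently of the others. For $k\le n$, let $\cS_{k,n}$ consist of those $Q\in\QQ_n$ for which the cubes of levels $k+1,\dots,n$ containing $Q$ are all retained. Put $\cS_n=\cS_{0,n}$. Then
\[
E=\bigcap_{n}\bigcup\{Q\in\cS_n:Q\subset I\}.
\]

A \emph{chain} is a finite family of cubes of the same level with connected union. We identify it with this union in geometric statements. A chain \emph{crosses} $P$ if it lies in $3P$ and meets both $P$ and $\partial(3P)$. For $q>0$ and $n\ge|P|$, set
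\begin{equation}\label{eq:mod}
X_q(P,n)=\min_\rho\sum_{Q\in\QQ_n}\rho(Q)^q,\qquad X_{q,n}=X_q(I,n).
\end{equation}
The minimum is over the \emph{admissible} $\rho\colon\QQ_n\to[0,\infty)$, those for which $\sum_{Q\in\gamma}\rho(Q)\ge1$ whenever a chain $\gamma\subset\cS_{|P|,n}$ crosses $P$. A minimizer is at most one, and it vanishes except on cubes of $\cS_{|P|,n}$ inside $3P$. In particular, $X_{q,n}$ is non-increasing in $q$. The function $M^{-n}$ on the cubes in $3I$ is admissible for $X_{q,n}$, so $q_c\le d$.

The variable $X_q(P,n)$ has the law of $X_{q,n-|P|}$. It depends only on the cubes in $3P$ of levels $|P|+1,\dots,n$, and we always choose minimizers that depend only on these cubes.

A \emph{weight} is a finitely supported function $a\ge0$ on the cubes of positive level. A chain \emph{visits} $P$ if one of its cubes is contained in $P$. We say that $a$ \emph{controls} a chain if the chain visits some cubes $P_1,\dots,P_m$ such that the $3P_i$ are pairwise disjoint and $\sum_ia(P_i)\ge1$. If $a$ is supported on levels at most $n$, then it controls a chain of level $L\ge n$ precisely when it controls the chain of its ancestors of level $n$.

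\begin{lemma}\label{lem:subst}
If a weight $a$, supported on levels at most $n$, controls every chain in $\cS_n$ that crosses $I$, then
\[
X_{q,n}\le\sum_Pa(P)^qX_q(P,n).
\]
\end{lemma}

\begin{proof}
Let $\rho_P$ be a minimizer for $X_q(P,n)$ and let $\rho=\max_Pa(P)\rho_P$. Suppose that $\gamma\subset\cS_n$ crosses $I$, and let $P_1,\dots,P_m$ be as above. Since $\diam\gamma\ge1\ge\diam(3P_i)$, the chain $\gamma$ is not contained in the interior of $3P_i$. Hence it has a subchain crossing $P_i$. These subchains are disjoint, so $\sum_{Q\in\gamma}\rho(Q)\ge\sum_ia(P_i)\ge1$. Finally, $\rho^q\le\sum_Pa(P)^q\rho_P^q$.
\end{proof}

The family $\QQ_k$ splits into $4^d$ classes, in each of which the cubes $3P$ are disjoint. So if $1\le k\le n$ and $\rho$ is admissible for $X_{q,k}$, then the lemma applies to $a=4^d\rho$ and yields
\begin{equation}\label{eq:subst}
X_{q,n}\le4^{dq}\sum_{P\in\QQ_k}\rho(P)^qX_q(P,n).
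\end{equation}

\begin{proposition}\label{prop:qc}
We have $\EE X_{q,n}\to0$ if and only if $\EE X_{q,k}<4^{-dq}$ for some $k\ge1$. The ratio $q_c/s$ is non-decreasing in $p$, and $q_c$ is right-continuous.
\end{proposition}

\begin{proof}
Take a minimizer $\rho$ in \eqref{eq:subst}. By independence, $\EE X_{q,k+l}\le4^{dq}\,\EE X_{q,k}\,\EE X_{q,l}$, which gives the first claim. Since $\EE X_{q,k}$ is a polynomial in $p$, it follows that $q_c$ is upper semicontinuous.

Let $p'<p$, $s'=s(p')$, $s=s(p)$, $q>q_c(p)$ and $q'=qs'/s$. Realize the process with parameter $p'$ by keeping each retained cube with probability $p'/p$, and mark its objects with a prime. If $\rho$ is a minimizer for $X_{q,n}$, its restriction to $\cS_n'$ is admissible for $X'_{q',n}$. The expected number of cubes of $\cS_n$ in $3I$ is $3^dM^{sn}$, so H\"older's inequality gives
\begin{align*}
\EE X'_{q',n}&\le(p'/p)^n\,\EE\sum_Q\rho(Q)^{q'}\\
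&\le M^{(s'-s)n}(\EE X_{q,n})^{s'/s}(3^dM^{sn})^{1-s'/s}\le3^d(\EE X_{q,n})^{s'/s}\to0 .
\end{align*}
Thus $q_c(p')/s'\le q_c(p)/s$. In particular $q_c$ is non-decreasing, and therefore right-continuous.
\end{proof}

\section{Conformal dimension of fractal percolation}\label{sec:cd}

Let $q,\alpha>0$. We call a realization \emph{$(q,\alpha)$-thin} if for each $j\ge1$ there are $n\ge j$ and a weight $a$, supported on subcubes of $I$ of levels $j,\dots,n$, such that
\begin{equation}\label{eq:thin}
\sum_Pa(P)^qM^{\alpha|P|}\le1
\end{equation}
and $a$ controls every chain in $\cS_n$ that lies in $I$ and has diameter at least $1/j$. For fixed $j$ and $n$ this involves finitely many cubes, so thinness is a measurable event. Theorems \ref{thm:main} and \ref{thm:phase} rest on the following three lemmas.

\begin{lemma}\label{lem:upper}
If $\EE X_{q,n}\to0$, then almost surely $E$ has a quasisymmetric image of upper box dimension at most $q$.
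\end{lemma}

\begin{lemma}\label{lem:thin}
If $E$ is totally disconnected (possibly empty), then the realization is $(q,\alpha)$-thin for all $q,\alpha>0$. If $\cdimh E<q$, then it is $(q,\alpha)$-thin for all small $\alpha>0$.
\end{lemma}

\begin{lemma}\label{lem:lower}
If, with positive probability, $E\ne\varnothing$ and the realization is $(q,\alpha)$-thin, then $\EE X_{q,n}\to0$.
\end{lemma}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:phase}]
Lemma \ref{lem:upper} gives $\cdimb E\le q_c$ almost surely. If $0<q<q_c$, then by Lemma \ref{lem:lower} the event that $E\neq\varnothing$ and the realization is $(q,1/i)$-thin for some integer $i$ has probability zero. By Lemma \ref{lem:thin}, $\cdimh E\ge q$ almost surely on $E\ne\varnothing$. This proves Theorem \ref{thm:main}.

If $p<p_c$, then Lemmas \ref{lem:thin} and \ref{lem:lower} apply with every $q>0$, so $q_c(p)=0$. If $p>p_c$, then with positive probability $E$ contains a nontrivial continuum, and so does each homeomorphic image of $E$. Hence $q_c(p)\ge1$. By right-continuity $q_c(p_c)\ge1$, and the remaining claims follow from the monotonicity of $q_c/s$.
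\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:upper}]
Let $\ell=8\cdot3^d$ and choose $K>1$ with $\sum_{z\in\Z^d}K^{-q|z|}\le2$. We will fix a large $n$, with $N:=M^n>2\ell$. Write $\cG_k=\QQ_{kn}$ and $\cA_k=\cS_{kn}$. For $Q\in\cG_{k+1}$, let $\hat Q$ be the cube of $\cG_k$ containing it.

\emph{Step 1: Cut-off functions.} For $P\in\cG_k$, let $\rho_P$ be a minimizer for $X_q(P,(k+1)n)$ and put
\[
\sigma_P(Q)=\min\Big\{1/\ell,\ \max_{\Delta(Q,Q')\le\ell}\rho_P(Q')\Big\},\qquad Q\in\cG_{k+1}.
\]
This function is again admissible. Indeed, either $\sigma_P\ge\rho_P$ along a given crossing chain, or the chain contains a cube with $\rho_P>1/\ell$. In the latter case it has at least $\ell$ cubes within $\Delta$-distance $\ell$ of that cube, and $\sigma_P=1/\ell$ on each of them.

For $Q\in\cS_{kn,(k+1)n}$, let $\delta_P(Q)\in[0,\infty]$ be the infimum of $\sum_{i=1}^m\sigma_P(Q_i)$ over sequences $Q_0\sim\dots\sim Q_m=Q$ in $\cS_{kn,(k+1)n}$ with $Q_0\subset P$. Let $\phi_P=\max\{0,1-\delta_P\}$. Then $\phi_P(Q)=1$ if $Q\subset P$. By admissibility, $\phi_P(Q)=0$ unless $Q$ lies in the interior of $3P$. Moreover,
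\begin{equation}\label{eq:phi}
|\phi_P(Q)-\phi_P(Q')|\le\max\{\sigma_P(Q),\sigma_P(Q')\}\qquad\text{if }Q\sim Q'.
\end{equation}

\emph{Step 2: The new sizes of the cubes.} For $Q\in\cG_{k+1}$, set
\[
\tau(Q)=\max\Big\{\theta,\ 2\sum_{P\sim\hat Q}\max_{Q'\sim Q}\sigma_P(Q')\Big\},
\]
where $0<\theta<1/4$. Then $\tau\le1/4$, and $\tau|_{\cG_{k+1}}$ depends only on the levels $kn+1,\dots,(k+1)n$. For $P\in\cG_k$ we have
\[
\EE\sum_{\hat Q=P}\tau(Q)^q\le N^d\theta^q+C(d,q)\,\EE X_{q,n}.
\]
Choose first $n$ and then $\theta$ so that the right side is at most $1/4$. Define $w(P)=K^{-\Delta(P,I)}$ on $\cG_0$, and recursively
\[
w(Q)=\sup_{Q'\in\cG_{k+1}}K^{-\Delta(Q,Q')}\tau(Q')w(\hat Q'),\qquad Q\in\cG_{k+1}.
\]
For cubes of the same level,
\begin{equation}\label{eq:w}
w(Q)\le K^{\Delta(Q,Q')}w(Q'),\qquad\theta w(\hat Q)\le\tau(Q)w(\hat Q)\le w(Q)\le\tfrac14w(\hat Q).
\end{equation}
The last inequality follows from the first one at the previous level, since $\Delta(\hat Q,\hat Q')\le\Delta(Q,Q')$. As $w|_{\cG_k}$ is independent of $\tau|_{\cG_{k+1}}$, the choice of $K$ gives $\EE\sum_{\cG_{k+1}}w^q\le\frac12\EE\sum_{\cG_k}w^q$. Hence, almost surely,
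\begin{equation}\label{eq:W}
W:=\sum_k\sum_{Q\in\cG_k}w(Q)^q<\infty.
\end{equation}

\emph{Step 3: Interpolation.} Call $g\colon\cA_k\to\R$ \emph{slow} if $|g(P)-g(P')|\le w(P)$ whenever $P\sim P'$. For $Q\in\cA_{k+1}$, define
\[
\Sigma(Q)=\sum_{P\in\cA_k}\phi_P(Q)\ge1,\qquad Tg(Q)=\Sigma(Q)^{-1}\sum_{P\in\cA_k}g(P)\phi_P(Q).
\]
Let $g$ be slow and let $Q\sim Q'$ be in $\cA_{k+1}$. If $\phi_P(Q')>0$, then $Q\subset3P$, and so $P\sim\hat Q$. Thus $Tg(Q)$ and $Tg(Q')$ are both averages of values $g(P)$ with $P\sim\hat Q$, and they lie within $w(\hat Q)$ of $g(\hat Q)$. The identity
\[
Tg(Q)-Tg(Q')=\Sigma(Q)^{-1}\sum_{P\in\cA_k}\big(g(P)-Tg(Q')\big)\big(\phi_P(Q)-\phi_P(Q')\big)
\]
and \eqref{eq:phi} now give $|Tg(Q)-Tg(Q')|\le\tau(Q)w(\hat Q)\le w(Q)$. So $Tg$ is slow. Also, by induction, $T^ig(Q)$ is an average of values $g(P)$ with $P$ within $\Delta$-distance $2$ of the ancestor of $Q$ in $\cG_k$.

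\emph{Step 4: The metric.} For each $x\in E$, fix nested cubes $Q_k(x)\in\cA_k$ containing $x$, with $Q_0(x)=I$. For $x\ne y$, let $k(x,y)$ be the largest $k$ with $Q_k(x)\sim Q_k(y)$. Then
\begin{equation}\label{eq:k}
N^{-k(x,y)-1}\le|x-y|\le2N^{-k(x,y)}.
\end{equation}
Given $P\in\cA_j$, let $g\colon\cA_j\to\R$ equal $K^{-3}w(P)$ within $\Delta$-distance $2$ of $P$, and $0$ elsewhere. It is slow by \eqref{eq:w}. By Step 3, the limit $f_P(x)=\lim_iT^ig(Q_{j+i}(x))$ exists and
\[
|f_P(x)-T^{k-j}g(Q_k(x))|\le\tfrac43w(Q_k(x))\qquad\text{for }k\ge j.
\]
Furthermore, $0\le f_P\le K^{-3}w(P)$. We have $f_P(x)=K^{-3}w(P)$ if $Q_j(x)=P$, and $f_P(x)=0$ if $\Delta(Q_j(x),P)>4$. Put $D(x,y)=\sup_P|f_P(x)-f_P(y)|$, where $P$ ranges over $\bigcup_j\cA_j$. We claim that, with $k=k(x,y)$,
\begin{equation}\label{eq:D}
K^{-3}\theta^2w(Q_k(x))\le D(x,y)\le4K^2w(Q_k(x)).
\end{equation}
For the lower bound, take $P=Q_{k+2}(x)$ and note that $\Delta(Q_{k+2}(y),P)>N$. For the upper bound, let $P\in\cA_j$. If $j\le k$, then $|f_P(x)-f_P(y)|\le4Kw(Q_k(x))$, because $T^{k-j}g$ is slow. If $j>k$ and $f_P(x)\ne f_P(y)$, then $\Delta(Q_j(z),P)\le4$ for some $z\in\{x,y\}$. In this case
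\[
|f_P(x)-f_P(y)|\le K^{-3}w(P)\le Kw(Q_j(z))\le K^2w(Q_k(x)).
\]

Thus $D$ is a metric on $E$. By \eqref{eq:w}, \eqref{eq:k} and \eqref{eq:D}, the identity map from $E$ to $(E,D)$ is quasisymmetric with
\[
\eta(t)=C\max\{t^{\log_N4},\,t^{\log_N(1/\theta)}\}.
\]
Finally, let $0<r<1$. Assign to $x\in E$ the first cube $Q_k(x)$ with $w(Q_k(x))\le r$. Such a cube has $w>\theta r$, so by \eqref{eq:W} at most $W(\theta r)^{-q}$ cubes occur. By \eqref{eq:D}, the points assigned to one cube form a set of $D$-diameter at most $4K^2r$. Hence $(E,D)$ has upper box dimension at most $q$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:thin}]
Fix $j$, and let $F$ be the union of all continua in $E$ of diameter at least $1/j$. If $\gamma_n\subset\cS_n$ are chains in $I$ of diameter at least $1/j$, for infinitely many $n$, then a subsequence converges in the Hausdorff metric to such a continuum. So if $F=\varnothing$, there are no such chains for large $n$, and $a=0$ will do. This proves the first claim.

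Assume now that $F\ne\varnothing$, and note that $F$ is compact. Let $f\colon E\to Y$ be $\eta$-quasisymmetric with $\dimh Y<q_0<q$. Below, the constants $c,C$ may depend on $f$ and $j$. There is $c>0$ such that $\diam f(A)\ge c$ whenever $A\subset E$ and $\diam A\ge1/j$. Choose $0<t<1$ with $\eta(t)\le1/2$. Each $x\in F$ has points $x_i\in E$ at the distances $t^i/(2j)$, $i\ge0$, and $f(x_i)$ is within $2^{-i}\diam Y$ of $f(x)$. It follows that
\begin{equation}\label{eq:holder}
\diam f(E\cap B(x,r))\le Cr^\beta\qquad(x\in F,\ r>0),
\end{equation}
where $\beta=\log2/\log(1/t)$ does not depend on $j$. Let $\alpha\le\beta(q-q_0)$.

Given $\eps>0$, cover $f(F)$ by finitely many open sets $U_i\subset Y$ that meet $f(F)$ and satisfy $\sum_i(\diam U_i)^{q_0}<\eps$. No point of $F$ is isolated in $E$, so $V_i=f^{-1}(U_i)$ has positive diameter. Define $k_i$ by $M^{-k_i-1}<\diam V_i\le M^{-k_i}$. If $\eps$ is small, then $k_i\ge j$ for all $i$. Let $\mathcal P$ consist of the cubes $P\subset I$ that, for some $i$, have level $k_i$ and meet $V_i$. Each $i$ contributes at most $3^d$ cubes. Put
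\[
a(P)=c^{-1}\diam f(E\cap7P)\qquad(P\in\mathcal P),
\]
and $a=0$ on the other cubes. If $P$ comes from $V_i$ and $x\in V_i\cap F$, then $7P$ lies within distance $5M^{-k_i}$ of $x$. Quasisymmetry gives $a(P)\le2c^{-1}\eta(15M)\diam U_i$, and \eqref{eq:holder} gives $a(P)\le CM^{-\beta|P|}$. Therefore
\[
\sum_Pa(P)^qM^{\alpha|P|}\le C\sum_Pa(P)^{q_0}\le C\eps,
\]
and \eqref{eq:thin} holds for small $\eps$.

Suppose that for infinitely many $n$ there is a chain $\gamma_n$ as above that $a$ does not control. After passing to a subsequence, $\gamma_n$ converges to a continuum $\gamma\subset F$, and the family $\mathcal P'\subset\mathcal P$ of cubes visited by $\gamma_n$ does not depend on $n$. This family covers $\gamma$. Indeed, a point $x\in\gamma\cap V_i$ is a limit of cubes of $\gamma_n$. Infinitely many of them have the same ancestor of level $k_i$, and this ancestor contains $x$.

Choosing greedily from the largest cube down, we find $P_1,\dots,P_m\in\mathcal P'$ such that the $3P_i$ are disjoint and the $7P_i$ cover $\gamma$. Since $f(\gamma)$ is connected, $\sum_ia(P_i)\ge c^{-1}\diam f(\gamma)\ge1$. So $a$ controls $\gamma_n$, which is a contradiction.
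\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lower}]
We first apply the usual zero-one argument for inherited properties \cite[Proposition 5.6]{LP}. If a realization is thin, then so is the rescaled realization inside each retained cube of level one in $I$. The probability $\pi$ of thinness therefore satisfies $\pi\le(1-p+p\pi)^{M^d}$. By the assumption and Lemma \ref{lem:thin}, $\pi$ exceeds the extinction probability. Strict convexity then forces $\pi=1$.

Take $P_0\in\QQ_1$ with $3P_0\subset I$, and condition on the retention of all cubes of level one in $3P_0$. The process in $3P_0$ is then a scaled copy of the process in $3I$. Let $G_{j,n}$ be the event that some weight, supported on cubes in $3I$ of levels $j,\dots,n$, satisfies \eqref{eq:thin} and controls all chains in $\cS_n$ that cross $I$. These events increase with $n$, and we conclude that $\PP(G_{j,n})\to1$ as $n\to\infty$, for every $j$.

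Fix $r>\max\{1,d/\alpha,d/q\}$, and write $\|\cdot\|_r$ for the norm in $L^r(\PP)$. Let $L\ge n\ge j$ and
\[
G=G_{j,n},\qquad x=\max_{j\le k\le n}\|X_{q,L-k}\|_r,\qquad X_P=X_q(P,L).
\]
On $G$, Lemma \ref{lem:subst} and \eqref{eq:thin} bound $X_{q,L}$ by the maximum of $M^{-\alpha|P|}X_P$ over $P\subset3I$ with $j\le|P|\le n$. This bound no longer involves the weight, and it gives
\begin{equation}\label{eq:good}
\|X_{q,L}1_G\|_r\le\Big(3^d\sum_{k\ge j}M^{(d-\alpha r)k}\Big)^{1/r}x .
\end{equation}

Off $G$, we use \eqref{eq:subst} with $\rho=M^{-j}$. In what follows, $P$ and $P'$ range over the $m=3^dM^{jd}$ cubes of level $j$ in $3I$. Let
\[
Z=\max_{\Delta(P,P')\ge3}\sqrt{X_PX_{P'}} .
\]
Apart from at most $5^d$ cubes near one that maximizes $X_P$, every $P$ has $X_P\le Z$. Thus
\[
X_{q,L}\le4^{dq}M^{-jq}\big(5^d\max_PX_P+mZ\big).
\]
Clearly $\|\max_PX_P\|_r\le m^{1/r}x$. The two factors in the definition of $Z$ are independent, so $\EE Z^{2r}\le m^2x^{2r}$. By the Cauchy--Schwarz inequality,
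\begin{equation}\label{eq:bad}
\|X_{q,L}1_{G^c}\|_r\le4^{dq}M^{-jq}m^{1/r}\big(5^d+m\,\PP(G^c)^{1/(2r)}\big)x.
\end{equation}
By the choice of $r$, we can fix first $j$ and then $n$ so that the right sides of \eqref{eq:good} and \eqref{eq:bad} are at most $x/4$. Then
\[
\|X_{q,L}\|_r\le\tfrac12\max_{j\le k\le n}\|X_{q,L-k}\|_r\qquad\text{for all }L\ge n,
\]
and hence $\|X_{q,L}\|_r\to0$.
\end{proof}

\section{The size of the dimension drop}\label{sec:gap}

In this section $\eps=1-p$ is small, and vectors are measured in the Euclidean norm. The constants $C$ do not depend on $\eps$, on the level, or on the exponents $q$ and $t$. Let $\kappa_2=\Gamma(1/4)^4/(8\pi^2)$.

\begin{lemma}\label{lem:asup}
As $\eps\to0$, we have $q_c\le d-(\kappa_d-o(1))\eps/\log M$. Here $\kappa_d>1$, and $\kappa_2$ is as above.
\end{lemma}

\begin{lemma}\label{lem:aslow}
For small $\eps$, we have $q_c\ge d-C\eps$. If $d=2$, then $q_c\ge2-(\kappa_2+o(1))\eps/\log M$.
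\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Since $s=d-(1+o(1))\eps/\log M$, the lemmas give the planar expansion, and also the two inequalities on some interval $[p_0,1)$. For $p<p_0$ the upper inequality is trivial after enlarging $C$. The lower one follows, after decreasing $c$, from $q_c(p)/s(p)\le q_c(p_0)/s(p_0)<1$.
\end{proof}

Before proving the lemmas, we compute the effect of a single hole and show how these effects accumulate. Let $\cT_k$ be the triangulation of $\R^d$ cut out by the hyperplanes $x_i\in M^{-k}\Z$ and $x_i-x_j\in M^{-k}\Z$. It divides each cube of $\QQ_k$ into $d!$ simplices, and $\cT_{k+1}$ refines $\cT_k$. A function is \emph{$\cT_k$-affine} if it is continuous and affine on each simplex of $\cT_k$ in its domain. The planar part of the next proposition is the classical computation of the polarization of a square, cf.\ \cite{PS}.

\begin{proposition}\label{prop:hole}
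There is $\kappa_d>1$, with $\kappa_2$ as above, for which the following holds. Given $\delta>0$, there are an odd $R\ge11$, an $m\ge1$, and $\cT_m$-affine functions $\chi_\xi$, supported in $(R-2)I$ and linear in $\xi\in\R^d$, such that
\[
\int_{RI\setminus I}|\xi+\nabla\chi_\xi|^t\le(R^d-\kappa_d+\delta)|\xi|^t
\]
for all $t$ close enough to $d$. If $d=2$, there are also functions $\chi^*_\xi$ of the same kind such that $\xi\cdot x+\chi^*_\xi(x)$ is constant on $I$ and
\[
\int_{RI}|\xi+\nabla\chi^*_\xi|^t\le(R^2+\kappa_2+\delta)|\xi|^t .
\]
\end{proposition}

\begin{proof}
It is enough to treat $|\xi|=1$ and $t=d$, with $\delta/2$ in place of $\delta$, using compactly supported functions in $W^{1,d}$ that are linear in $\xi$. One then approximates the functions for the basis vectors by piecewise affine ones, keeping the constraint on $I$, and uses continuity in $t$.

For $d\ge3$, take $\chi_\xi(x)=h\psi(x)\,\xi\cdot x$, where $h>0$ and $\psi$ is a smooth cut-off equal to $1$ on $I$. Since $\int_{RI\setminus I}\xi\cdot\nabla\chi_\xi=-h$, the first integral is $R^d-1-dh+O(h^2)$. A small $h$ gives $\kappa_d>1$.

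For $d=2$, move the centre of $I$ to the origin. Let $z=\Psi(\zeta)$ map $\{|\zeta|>1\}$ conformally onto the exterior of $I$, with $\Psi(\zeta)/\zeta\to c_0>0$ at infinity. Here $c_0=\Gamma(1/4)^2/(4\pi^{3/2})$ is the logarithmic capacity of the unit square \cite{PS}, so $\kappa_2=2\pi c_0^2$. By the fourfold symmetry, $\Psi(\zeta)=c_0\zeta+O(|\zeta|^{-3})$. For $\zeta=re^{i\varphi}$, $\xi=e^{i\vartheta}$ and a large $L$, put
\[
u_\pm=c_0L\,\frac{r\pm r^{-1}}{L\pm L^{-1}}\cos(\varphi-\vartheta),\qquad1\le r\le L.
\]
The Dirichlet integral is conformally invariant, and for $u_\pm$ it equals
\[
\pi c_0^2L^2\,\frac{1\mp L^{-2}}{1\pm L^{-2}}=\pi c_0^2L^2\mp\kappa_2+o(1).
\]
The area enclosed by $\Psi(\{r=L\})$ is $\pi c_0^2L^2+o(1)$. On $L\le r\le2L$, interpolate with a cut-off between $\xi\cdot c_0\zeta$ and $\xi\cdot z$. The Dirichlet integral over this region differs from its area by $O(L^{-2})$. Let $u_\pm=\xi\cdot z$ for $r\ge2L$. Extend $u_+$ into $I$ by a linear Sobolev extension, and $u_-$ by zero. Then $\chi_\xi=u_+-\xi\cdot z$ and $\chi_\xi^*=u_--\xi\cdot z$ are as required.
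\end{proof}

Fix $\delta$, $R$ and $m$ as in the proposition; from now on $C$ may depend on them. Consider random sets $\Omega_0\supset\Omega_1\supset\cdots$, where $\Omega_0$ is deterministic and $\Omega_k$ is a finite union of cubes of $\QQ_k$. The \emph{holes} of step $k$ are the cubes of $\QQ_{k+1}$ that lie in $\Omega_k$ but not in $\Omega_{k+1}$. We assume the following.
\begin{enumerate}
\item[(H)] Given $\Omega_0,\dots,\Omega_k$, each cube of $\QQ_{k+1}$ in $\Omega_k$ is a hole with probability $\eps+O(\eps^2)$, and any two of them are both holes with probability $O(\eps^2)$.
\end{enumerate}
Let $u_k$ be $\cT_{k+m}$-affine functions on sets $U_k$, determined by $\Omega_0,\dots,\Omega_k$. We assume that either $U_k=\Omega_k$ for all $k$, or $U_k=\Omega_0$ and $\nabla u_k=0$ off $\Omega_k$ for all $k$.

A cube $Q\in\QQ_{k+1}$ in $U_k$ is \emph{flat} if $RQ\subset U_k$ and $u_k$ is affine on $RQ$. A hole $Q$ is \emph{regular} if it is flat and $3RQ$ contains no other hole of the same step. In that case $RQ$ is disjoint from $RQ'$ for all the other holes $Q'$. The \emph{energy} of $u_k$ on a set $A$ is $\int_{A\cap U_k}|\nabla u_k|^t$, and $e(Q)$ denotes its energy on $RQ$.

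\begin{proposition}\label{prop:iterate}
Let $\lambda\in\R$. Suppose that at each step $k$:
\begin{enumerate}
\item $u_{k+1}=u_k$ outside the union of the cubes $(R-2)Q$ over the holes $Q$;
\item for each regular hole $Q$, the energy of $u_{k+1}$ on $RQ$ is at most $e(Q)+\lambda\int_Q|\nabla u_k|^t$;
\item the energy of $u_{k+1}$ on the union of the cubes $RQ$ over the other holes is at most $C$ times the sum of $e(Q)$ over these holes.
\end{enumerate}
Then, for small $\eps$ and all $n$,
\[
\EE\sum_{Q\in\QQ_n,\,Q\subset U_n}(\osc_Qu_n)^t\le C\left(M^{d-t}\big(1+(\lambda+\delta)\eps\big)\right)^n .
\]
\end{proposition}

\begin{proof}
Let $\cE_k$ be the total energy of $u_k$. Call a facet of a simplex $S\in\cT_{k+m}$ in $U_k$ a \emph{crease} of $S$, unless the simplex on its other side lies in $U_k$ and $u_k$ has the same gradient there. Put
\[
\cR_k=\sum_S\#\{\text{creases of }S\}\int_S|\nabla u_k|^t .
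\]
If $Q$ is not flat, then among the simplices in $RQ\cap U_k$ on which $|\nabla u_k|$ is largest, one has a crease. Since $RQ$ consists of boundedly many simplices, we get
\begin{equation}\label{eq:flat}
\sum_{Q\text{ not flat}}e(Q)\le C\cR_k,\qquad\sum_Qe(Q)\le C\cE_k .
\end{equation}
Write $\EE_k$ for the expectation given $\Omega_0,\dots,\Omega_k$. A flat cube in $\Omega_k$ is a regular hole with probability $\eps+O(\eps^2)$, and a non-regular hole with probability $O(\eps^2)$. So (1)--(3) and \eqref{eq:flat} give
\[
\EE_k\cE_{k+1}\le(1+\lambda\eps+C\eps^2)\cE_k+C\eps\cR_k .
\]

Refining the triangulation without changing the function or its domain divides $\cR_k$ by $M$. Indeed, each crease splits into $M^{d-1}$ creases, belonging to simplices whose volume is smaller by the factor $M^d$. By (1), the holes affect this count only inside the cubes $RQ$. There the contribution to $\cR_{k+1}$ is at most $d+1$ times the energy. Hence
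\[
\EE_k\cR_{k+1}\le M^{-1}\cR_k+C\eps\cE_k .
\]
For $Z_k=\cE_k+\sqrt\eps\,\cR_k$ and small $\eps$, we obtain
\begin{align*}
\EE_kZ_{k+1}&\le(1+\lambda\eps+C\eps^{3/2})\cE_k+(M^{-1}+C\sqrt\eps)\sqrt\eps\,\cR_k\\
&\le\big(1+(\lambda+\delta)\eps\big)Z_k .
\end{align*}
It remains to note that $(\osc_Qu_n)^t\le CM^{(d-t)n}\int_Q|\nabla u_n|^t$, because $Q\in\QQ_n$ consists of boundedly many simplices of $\cT_{n+m}$.
\end{proof}

Let $Q\in\QQ_{k+1}$ be flat, let $\xi$ be the gradient of $u_k$ on $RQ$, and let $h_Q$ be the homothety from $I$ onto $Q$. By \emph{inserting $\chi$ at $Q$} we mean adding the function $M^{-k-1}\chi_\xi\circ h_Q^{-1}$. This function is $\cT_{k+1+m}$-affine, is supported in $(R-2)Q$, and vanishes if $\xi=0$.

\begin{proof}[Proof of Lemma \ref{lem:asup}]
Let $U_k=\Omega_k$ be the union of the cubes of $\cS_k$ in $3I$. Let $u_0$ be $\cT_0$-affine, equal to $1$ on $I$ and to $0$ on $\partial(3I)$. Obtain $u_{k+1}$ from $u_k$ by inserting $\chi$ at each regular hole and restricting to $\Omega_{k+1}$. The values on $I$ and on $\partial(3I)$ never change, because $\xi=0$ if $RQ$ meets the interior of $I$. So $Q\mapsto\osc_Qu_n$ is admissible for $X_{t,n}$.

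Proposition \ref{prop:iterate} applies with $\lambda=-\kappa_d+\delta$. For $t=d-(\kappa_d-3\delta)\eps/\log M$ it gives $\EE X_{t,n}\to0$. Thus $q_c\le t$ for small $\eps$, and $\delta$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:aslow}]
\emph{Step 1: A subcarpet.} We use the regular subtrees of Chayes, Chayes and Durrett \cite{CCD}, which also serve for the lower bounds in \cite{AEP}. Every cube is $0$-sound. A cube is $(j+1)$-sound if all but at most one of its $M^d$ children are retained and $j$-sound. It is \emph{sound} if it is $j$-sound for all $j$. Thus a cube is sound exactly when all but at most one of its children are retained and sound.

The probability $y_j$ of not being $j$-sound satisfies $y_{j+1}\le M^{2d}(\eps+y_j)^2$. For small $\eps$, induction gives $y_j\le4M^{2d}\eps^2$. Hence a cube fails to be retained and sound with probability $\beta=\eps+O(\eps^2)$.

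Condition on the event that $J=I+e_1$ is sound, which has positive probability. Let $\Omega_0=J$, and let $\Omega_{k+1}$ be the union of the retained and sound children of the level $k$ cubes of $\Omega_k$. Given $\Omega_0,\dots,\Omega_k$, these cubes independently lose at most one child each, a given child with probability $\beta/(1+(M^d-1)\beta)$. So (H) holds.

Call $\{x_1=1\}\cap J$ and $\{x_1=2\}\cap J$ the left and right faces of $J$. A chain of level $n$ in $\Omega_n$ that joins them belongs to $\cS_n$ and crosses $I$. Let $q>1$ and $t=q/(q-1)$. Suppose that we find random functions $\mu_n\ge0$ on $\QQ_n$ such that
\begin{equation}\label{eq:dual}
\sum_Q\rho(Q)\mu_n(Q)\ge1\ \text{ for all admissible }\rho,\qquad\sup_n\EE\sum_Q\mu_n(Q)^t<\infty .
\end{equation}
H\"older's inequality then gives $X_{q,n}\ge(\sum_Q\mu_n(Q)^t)^{1-q}$. By Jensen's inequality, $\EE X_{q,n}$ stays away from zero, also without the conditioning. Hence $q_c\ge q$.

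\emph{Step 2: Flows.} We construct divergence-free vector fields $V_k$ on $J$, starting with $V_0=e_1$. Each $V_k$ vanishes off $\Omega_k$, has total flux one through the left face and through the right face, and has normal component zero on the other faces of $J$. On each cube of $\QQ_k$, the $i$th component of $V_k$ is an affine function of $x_i$ alone. Such a field is determined by its fluxes through the faces of these cubes, which are subject only to Kirchhoff's law.

To define $V_{k+1}$, spread the flux through each face of level $k$ evenly over those of its $M^{d-1}\ge3$ subfaces that are not faces of holes. At most two subfaces are excluded. Let $P$ be a cube of level $k$ in $\Omega_k$. If neither $P$ nor a cube sharing a face with $P$ contains a hole, keep $V_{k+1}=V_k$ on $P$. Otherwise, note that the remaining children of $P$ are connected through common faces, and route the prescribed fluxes along a spanning tree. No new flux exceeds the total absolute flux through $\partial P$, so
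\[
\int_P|V_{k+1}|^t\le C\int_P|V_k|^t\qquad\text{for }1\le t\le3.
\]
The second case has conditional probability $O(\eps)$. Therefore $\EE\int_J|V_n|^t\le(1+C\eps)^n$.

Let $\mu_n(Q)$ be the total absolute flux of $V_n$ through $\partial Q$ for $Q\subset\Omega_n$, and zero otherwise. Decomposing the flow into paths and cycles gives the first condition in \eqref{eq:dual}. Also
\[
\mu_n(Q)^t\le CM^{(d-(d-1)t)n}\int_Q|V_n|^t,\qquad d-(d-1)t=-\frac{d-q}{q-1}.
\]
So the second condition holds for $q=d-C'\eps$, if $C'$ is large and $\eps$ is small. This proves the first claim.

\emph{Step 3: Stream functions in the plane.} Let $d=2$, $U_k=J$ and $u_0(x)=x_2$. Call a square of $\QQ_k$ \emph{old} if it lies in $J$ but not in $\Omega_k$, or if it lies outside $J$ and has a side on the top or bottom side of $J$. We construct $u_k$ so that it is $0$ on the bottom side, $1$ on the top side, and constant on $S\cap J$ for each old square $S$.

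At each regular hole $Q$, insert $\chi^*$. The function becomes constant on $Q$. It does not change on the old squares, because $\xi=0$ if $RQ$ meets the interior of one.

Let $H$ be a component of the union of the remaining holes. Each square of level $k$ contains at most one hole, and this hole cannot touch two opposite sides of the square. So a connected union of holes inside one row or column of $\QQ_k$ has at most two holes. As $M\ge3$, the set $H$ cannot join the two sides of any row or column. This has two consequences. First, $H$ has at most four holes. Second, the old squares that meet $H$ intersect pairwise, and so $u_k$ has the same value on all of them.

Give this value to all the vertices of $\cT_{k+1+m}$ in $H$. If $H$ meets no old square, use any value that $u_k$ takes on $H$. Leave the other vertices unchanged. The resulting function is constant on $H$ and unchanged on the old squares. If $Q\subset H$ is a hole, then the affected simplices lie in $9Q$, and the gradient on them is at most $C\max_{9Q\cap J}|\nabla u_k|$. Doing this for every $H$ defines $u_{k+1}$, and Proposition \ref{prop:iterate} applies with $\lambda=\kappa_2+\delta$.

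For all but finitely many $y\in(0,1)$, the level set $\{u_n=y\}$ contains a polygonal arc from the left side of $J$ to the right side, and it misses the old squares. The squares of level $n$ in $J$ that meet this arc form a chain in $\Omega_n$. Hence $\sum_{Q\subset J}\rho(Q)1_{u_n(Q)}(y)\ge1$ for each admissible $\rho$. Integrating in $y$ gives the first condition in \eqref{eq:dual} with $\mu_n(Q)=\osc_Qu_n$ for $Q\subset J$. By Proposition \ref{prop:iterate}, the second condition holds for $t=2+(\kappa_2+2\delta)\eps/\log M$. Therefore
\[
q_c\ge\frac t{t-1}\ge2-\frac{(\kappa_2+2\delta)\eps}{\log M}
\]
for small $\eps$. Since $\delta$ is arbitrary, the proof is complete.
\end{proof}

\begin{remarks}
\emph{a)} By Proposition \ref{prop:qc}, the conformal dimension of $E$ is the infimum of those $q$ for which $\EE X_{q,n}<4^{-dq}$ for some $n\ge1$. Each such inequality involves only finitely many configurations, so $\cdimh E$ can in principle be approximated from above by finite computations.

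\emph{b)} By Theorem \ref{thm:phase}, the conformal dimension can equal $1$ only at $p=p_c$. We do not know whether $q_c(p_c)>1$, or whether $q_c$ is left-continuous on $(p_c,1)$.

\emph{c)} Our lower bounds also hold for the global conformal dimension, where one only allows quasisymmetries of $\R^d$. The metric of Lemma \ref{lem:upper} is defined on $E$ alone, so our upper bounds do not carry over. For the global dimension, \eqref{eq:RS} is proved in \cite{RS}.
\end{remarks}

\end{document}
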